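\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{The}{Theorem}[section]
\newtheorem{Cor}[The]{Corollary}
\newtheorem{Pro}[The]{Proposition}
\newtheorem{Lem}[The]{Lemma}
\theoremstyle{remark}
\newtheorem{Rem}[The]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Alg}{\mathbb{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\spinc}{\mathrm{Spin}^c}
\newcommand{\HM}{\mathit{HM}}
\newcommand{\Lef}{\mathrm{Lef}}
\newcommand{\Tors}{\mathrm{Tors}}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}

\begin{document}

\title{Non-separating Gluing Formulae\\ and the Simple Type Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
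We prove a gluing formula for Seiberg--Witten invariants along an arbitrary connected non-separating hypersurface, with no condition on the $\spinc$ structure. It implies the simple type conjecture for every closed 4-manifold with $b^+\ge2$ and $b_1>0$. We also obtain a sharp bound on the number of one-dimensional classes that a non-zero invariant can involve.
\end{abstract}

\tableofcontents

\section{Introduction and statement of results}

This paper extends the gluing theory of Seiberg--Witten invariants to hypersurfaces that do not separate the 4-manifold, and derives a vanishing theorem from the extension. Our starting point is the formula of Carey and Wang \cite[Theorem 1.2]{CW}. It applies to a separating hypersurface $Y$ on which the $\spinc$ structure is non-torsion, and it writes each invariant as a pairing of two Floer classes. When $Y$ does not separate, its complement is a single cobordism $W$ from $Y$ to itself, and the pairing becomes a trace. This trace is much more rigid than a pairing. Since $W$ is connected, the map it induces commutes with the action of the point class $U$, and that action is nilpotent. So the trace vanishes as soon as a factor of $U$ is inserted.

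Throughout, $X$ is a smooth, closed, connected, oriented 4-manifold with $b^+(X)\ge2$ and a homology orientation. For a connected manifold $V$ put
\[
\Alg(V)=\Z[U]\otimes\Lambda^*\bigl(H_1(V;\Z)/\Tors\bigr),\qquad \deg U=2 .
\]
The invariant of a $\spinc$ structure $\s$ is a homomorphism $SW_X(\s,\cdot):\Alg(X)\to\Z$, supported in degree
\[
d(\s)=\tfrac14\bigl(c_1(\s)^2-2\chi(X)-3\sigma(X)\bigr).
\]

The paper is organised as follows. Section 2 lists the results that we quote. Section 3 treats a closed, connected, oriented, non-separating hypersurface $Y\subset X$. Let $W$ be $X$ cut open along $Y$, and let $H$ be the kernel of $H^2(X;\Z)\to H^2(W;\Z)$. The $\spinc$ structures that agree with $\s$ on $W$ are the $\s+h$ with $h\in H$. In Subsection \ref{sub:coeff} we define a family of \emph{admissible} characters $\lambda$ of $H$. They are the complex characters, multiplied in one case by a fixed Novikov weight. Each gives a reduced monopole Floer group $\HM(Y,\ft;\lambda)$, where $\ft=\s|_Y$, and each $z\in\Alg(W)$ gives an endomorphism $\HM(z|W,\s;\lambda)$ of that group. We write $\Lef$ for the alternating trace with respect to the mod 2 grading.

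\begin{The}\label{thm:glue}
Let $Y\subset X$ be any connected non-separating hypersurface, $\s$ any $\spinc$ structure on $X$, and $\lambda$ an admissible character. Then $\HM(Y,\ft;\lambda)$ is finite-dimensional, $U$ acts nilpotently on it, and for every $z\in\Alg(W)$ of even degree
\begin{equation}\label{eq:glue}
\sum_{h\in H}\lambda(h)\,SW_X(\s+h,z)=\pm\,\Lef\bigl(\HM(z|W,\s;\lambda)\bigr).
\end{equation}
The sign does not depend on $\lambda$. These formulae determine each integer $SW_X(\s+h,z)$ separately.
\end{The}

Classes of odd degree are reduced to this case by a connected sum with $S^1\times S^3$; see Proposition \ref{pro:closed}(c).

For separating hypersurfaces, Kronheimer and Mrowka removed the non-torsion hypothesis of \cite{CW} in their book \cite{KM}. Several cases of \eqref{eq:glue} are known. Fr\o yshov \cite[Theorem 7]{Fr} proved it for rational homology spheres and $z=U^n$. For $z=1$, a non-torsion version is in \cite[\S2.5]{KM2} (see also \cite{Je}). Lin and Miller Eismeier \cite[Proposition 2.1]{LM} state a version for $z=1$ when $H^2(X;\R)\to H^2(Y;\R)$ is non-zero, and describe it as known to experts. Zemke \cite{Ze} proved the analogue for the mod 2 Heegaard Floer mixed invariants. Theorem \ref{thm:glue} covers all pairs $(Y,\ft)$, allows insertions, and distinguishes $\spinc$ structures that differ by torsion. Its analytic part follows \cite{KM}.

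Section 4 contains the main consequence. Let $K$ be the field of fractions of $\Z[H_1(X;\Z)/\Tors]$, and let
\[
\rho(X)=\dim_K H_1(X;K)
\]
be the rank of the Alexander module. If $b_1(X)>0$ then $0\le\rho(X)\le b_1(X)-1$. We have $\rho(X)=0$ whenever some epimorphism $\pi_1(X)\to\Z$ has finitely generated kernel.

\begin{The}\label{thm:vanish}
Suppose that $b_1(X)>0$ and that
\[
SW_X(\s,\,U^k\gamma_1\cdots\gamma_l)\neq0
\]
for some $\gamma_1,\dots,\gamma_l\in H_1(X;\Z)$. Then one of the following holds:
\begin{enumerate}
\item[(a)] $k=0$ and $l\le\rho(X)$;
\item[(b)] $l=b_1(X)=\rho(X)+1$.
\end{enumerate}
\end{The}

Both alternatives occur, and the bound in (a) is attained for every $l$. Indeed, by Proposition \ref{pro:closed}(c), the manifolds $T^4\#\,l(S^1\times S^3)$ and $K3\,\#\,l(S^1\times S^3)$ have invariant $\pm1$ on the product of the $l$ new loops. For $l\ge1$ their ranks are $\rho=l$ and $\rho=l-1$.

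One says that $X$ has \emph{simple type} if $SW_X(\s,U^k)=0$ for all $\s$ and all $k\ge1$. The simple type conjecture \cite[Conjecture 1.6.2]{KM} asserts this for every $X$ with $b^+\ge2$. Ozsv\'ath and Szab\'o \cite{OS2} use the stronger condition that $SW_X(\s,\cdot)$ vanish identically whenever $d(\s)\ne0$; we call this \emph{strong simple type}. Theorem \ref{thm:vanish} immediately gives:

\begin{Cor}\label{cor:simple}
\begin{enumerate}
\item[(a)] Every $X$ with $b_1(X)>0$ has simple type.
\item[(b)] Every $X$ with $b_1(X)\ge2$ and $\rho(X)=0$ has strong simple type.
\end{enumerate}
\end{Cor}

The conjecture was known under hypotheses on the smooth structure, for instance for symplectic manifolds \cite{Ta}. Under purely topological hypotheses, the earlier results we know of are congruences. Kato, Nakamura and Yasui \cite{KNY} proved simple type mod 2 when $b^+-b_1\equiv3\pmod4$, $b^+-b_1>1$, and a condition on cup products holds. For $b_1=0$ there are divisibility theorems in \cite{BF,KKNY}. If $X$ contains a non-separating rational homology sphere, Corollary \ref{cor:simple}(a) follows at once from Fr\o yshov's formula, and the mod 2 Heegaard Floer analogue of (a) follows from Zemke's. We have not found either consequence recorded.

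The case $l=b_1(X)$ of Theorem \ref{thm:vanish} is beyond the reach of \eqref{eq:glue}. We treat it by localisation on cyclic covers of large prime degree. Comparing invariants modulo $p$ under a $\Z/p$ action is an idea of Ruan and Wang \cite{RW} and Fang \cite{Fa}, developed by Nakamura \cite{Na} and Baraglia \cite{Ba}. The method also gives a second proof of Corollary \ref{cor:simple}(a) that uses no monopole Floer groups (Remark \ref{rem:second}).

We do not prove the conjecture for $b_1=0$. Subsection \ref{sub:zero} shows that it is equivalent to the statement that $k=0$ in Theorem \ref{thm:vanish}(b). It also shows that, for $b_1=0$, the invariants $SW_X(\s,U^k)$ with $k\ge1$ are unchanged by surgeries between null-homologous tori.

\section{Seiberg--Witten invariants and Floer homology: review}

We begin with the closed invariants.

\begin{Pro}\label{pro:closed}
\begin{enumerate}
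\item[(a)] $SW_X(\s,\cdot)$ is non-zero for only finitely many $\s$.
\item[(b)] \cite{FS} Let $\hat\s$ on $X\#\CPb$ restrict to $\s$, with $d(\hat\s)=d(\s)-2m\ge0$. Then $SW_{X\#\CPb}(\hat\s,z)=SW_X(\s,U^mz)$.
\item[(c)] \cite[Proposition 2.2]{OS} Let $X_\gamma$ be obtained by surgery on a loop $\gamma$ that is primitive in $H_1(X;\Z)/\Tors$. The $\spinc$ structures on $X$ and $X_\gamma$ correspond bijectively, and $SW_X(\s,z\gamma)=\pm SW_{X_\gamma}(\s,z)$. In particular, $SW_{X\#(S^1\times S^3)}(\s,z\gamma)=\pm SW_X(\s,z)$, where $\gamma$ is the new loop.
\item[(d)] \cite[Theorem 1.4]{OS} Suppose that $X$ contains a connected surface of genus $g\ge1$ whose homology class is non-torsion and has non-negative square. Then $SW_X(\s,U^gz)=0$ for all $\s$ and $z$.
\end{enumerate}
\end{Pro}

We use monopole Floer homology in the form of \cite{KM}. Let $(Y,\ft)$ be a closed connected $\spinc$ 3-manifold. Let $\Gamma$ be a local system of one-dimensional vector spaces on the blown-up configuration space $\B^\sigma(Y,\ft)$. There is a map $j:\check{\HM}_\bullet\to\widehat{\HM}_\bullet$ of mod 2 graded modules over the polynomials in $U$. Its image is the \emph{reduced} group $\HM(Y,\ft;\Gamma)$, which is finite-dimensional \cite[\S22]{KM}. If $c_1(\ft)$ is torsion, the groups have a relative $\Z$-grading in which $U$ has degree $-2$. If it is non-torsion, there are no reducible critical points and $j$ is an isomorphism.

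Now let $(V,\s_V)$ be a connected, homology oriented $\spinc$ cobordism, and let $\Gamma_V$ be a $V$-morphism between local systems on its ends \cite[\S23.3]{KM}. We identify $\Alg(V)$ with the cohomology of $\B^\sigma(V,\s_V)$.

\begin{Pro}[{\cite[\S\S23, 26, 28.3, 39.3]{KM}}]\label{pro:floer}
Each homogeneous $z\in\Alg(V)$ gives maps $\HM(z|V,\s_V)$ on $\check{\HM}_\bullet$ and $\widehat{\HM}_\bullet$. They are linear in $z$, homogeneous for the mod 2 grading, and commute with $j$. They have the following properties.
\begin{enumerate}
\item[(a)] For a composite $V=V_1\cup V_2$ with the composite morphism,
\[
\HM(z_2|V_2,\s_2)\circ\HM(z_1|V_1,\s_1)=\pm\sum_{\s'|_{V_i}=\s_i}\HM(z_1z_2|V,\s').
\]
\item[(b)] $\HM(Uz|V,\s_V)=U\circ\HM(z|V,\s_V)=\HM(z|V,\s_V)\circ U$.
\item[(c)] If both ends are the same $(Y,\ft)$, with $c_1(\ft)$ torsion, the map has degree $\frac14\bigl(c_1(\s_V)^2-2\chi(V)-3\sigma(V)\bigr)-\deg z$.
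\item[(d)] Up to sign, the map is unchanged if $V$ is blown up and $\s_V$ is extended so that $c_1$ is $\pm1$ on the exceptional sphere.
\end{enumerate}
\end{Pro}

We also need non-exact perturbations; see \cite[\S\S29--31]{KM} and \cite[\S2]{KLT}. Let $\mathbb K$ be the Novikov field of series $\sum c_iq^{r_i}$ with $c_i\in\C$ and real exponents $r_i\to+\infty$. Suppose that $c_1(\ft)$ is torsion and that the Chern--Simons--Dirac functional is perturbed by a closed, non-exact 2-form $\omega$. Again there are no reducible critical points. The Floer complex is defined for any rank one system over $\mathbb K$ whose holonomy along each loop lies in $\C^*q^{w}$, where $w$ is the drop of the functional along the loop. It is finite-dimensional and relatively $\Z$-graded. Cobordism maps satisfying (a) and (b) are defined when $\omega$ extends as a closed form and $\Gamma_V$ is weighted by energy in the same way.

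In both situations without reducibles, the complex is generated by a finite set of irreducible critical points. The map $\HM(z|V,\s_V)$ is then induced by the chain map with matrix entries
\begin{equation}\label{eq:entries}
\sum_\zeta\bigl\langle z,[M_\zeta(a,V^*,b)]\bigr\rangle\,\Gamma_V(\zeta).
\end{equation}
Here $V^*$ is $V$ with cylindrical ends, and $\zeta$ runs over the homotopy classes of configurations from $a$ to $b$. The brackets denote evaluation of a \v Cech cocycle representing $z$ and transverse to the strata \cite[\S\S21, 25.3]{KM}.

\section{Gluing formulae along a non-separating hypersurface}

Let $X$, $Y$, $W$, $H$, $\s$ and $\ft$ be as in the introduction.

\subsection{The Floer group of the cut: coefficients and nilpotence}\label{sub:coeff}

\begin{Lem}\label{lem:bplus}
If $r$ is the rank of $H_2(Y;\R)\to H_2(X;\R)$, then $b^+(X)=b^+(W)+r$.
\end{Lem}
\begin{proof}
The image $J$ of this map is isotropic. A class in $H_2(X;\R)$ comes from $W$ exactly when its intersection with $Y$ vanishes in $H_1(Y;\R)$, that is, when it lies in $J^\perp$. So $b^+(W)=b^+(J^\perp/J)=b^+(X)-r$.
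\end{proof}

Hence at least one of the following holds. We fix one that does.
\begin{enumerate}
\item[(i)] $c_1(\ft)$ is non-torsion.
\item[(ii)] $c_1(\ft)$ is torsion, and there is a closed 2-form $\omega$ on $X$ with $[\omega|_Y]\ne0$.
\item[(iii)] $c_1(\ft)$ is torsion and $b^+(W)\ge1$.
\end{enumerate}

The group $H$ is the image of the Mayer--Vietoris map $\delta:H^1(Y;\Z)\to H^2(X;\Z)$, which up to sign is Poincar\'e dual to $H_2(Y)\to H_2(X)$. Loops in $\B^\sigma(Y,\ft)$ are classified by $H^1(Y;\Z)$. We fix the sign of $\delta$ so that inserting the loop $u$ in a neck along $Y$ changes $\s$ to $\s+\delta u$.

In cases (i) and (iii) we use exact perturbations, and every homomorphism $\lambda:H\to\C^*$ is \emph{admissible}. In case (ii) we perturb by $\omega$. The drop of the functional along a loop $u$ is then a fixed multiple of $\langle\delta u\cup[\omega],[X]\rangle$, and we denote it by $w(\delta u)$. The admissible characters in this case are
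\[
\lambda(h)=\lambda_0(h)\,q^{w(h)}\in\mathbb K^*,\qquad \lambda_0\in\mathrm{Hom}(H,\C^*).
\]
A finitely supported function $f:H\to\Z$ is determined by the sums $\sum\lambda(h)f(h)$ for admissible $\lambda$: set $q=1$ and use the linear independence of characters. With Proposition \ref{pro:closed}(a), this gives the last assertion of Theorem \ref{thm:glue}.

Write $\Bbbk$ for $\C$ or $\mathbb K$, as appropriate. Fix a spinor bundle for $\s$ and use its restrictions to $Y$ and $W$. Define
\[
\Gamma=\mathcal C^\sigma(Y,\ft)\times_{\mathcal G(Y)}\Bbbk ,
\]
where the gauge group acts through its group of components, so that the holonomy around the loop $u$ is $\lambda(\delta u)$. This is a rank one version of the covering-space construction in \cite[\S3.5]{CW}.

A configuration $\gamma$ on $W$ has boundary values $\gamma_0$ and $\gamma_1$. Let $\Gamma_W(\gamma)$ send $[\gamma_0,x]$ to $[\gamma_1,x]$. The two restrictions $u_0,u_1$ of a class in $H^1(W;\Z)$ are dual to surfaces that are homologous in $X$, so $\delta u_0=\delta u_1$. Therefore $\Gamma_W(\gamma)$ is invariant under gauge transformations on $W$, and $\Gamma_W$ is a $W$-morphism.

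If $a$ is irreducible, a homotopy class $\zeta$ from $a$ to itself over $W$ closes up to a $\spinc$ structure $\s+h(\zeta)$ on $X$, and
\begin{equation}\label{eq:weight}
\Gamma_W(\zeta)=\lambda(h(\zeta)).
\end{equation}
Indeed, both sides equal $1$ if $\gamma_0=\gamma_1$, and both are multiplied by $\lambda(\delta u)$ when a loop $u$ is appended. We write $\HM(Y,\ft;\lambda)$ and $\HM(z|W,\s;\lambda)$ for the reduced group and the map defined by $\Gamma$ and $\Gamma_W$.

\begin{Lem}\label{lem:nil}
$U$ acts nilpotently on the finite-dimensional space $\HM(Y,\ft;\lambda)$.
\end{Lem}
\begin{proof}
In cases (ii) and (iii) the space is $\Z$-graded and $U$ lowers the degree.

In case (i), a loop in $\B^\sigma(Y,\ft)$ defines a $\spinc$ structure on $S^1\times Y$, with topological energy $\mathcal E=-\pi^2c_1^2$ and index $\mathrm{gr}=\frac14c_1^2$. So $\mathcal E+4\pi^2\,\mathrm{gr}$ vanishes on loops. There are finitely many critical points, so this quantity is bounded on the set of all homotopy classes of paths between critical points. The $n$th power of the chain map $U$ counts chains of trajectories with total index $2n$ and non-negative total energy. For large $n$ there are no such chains.
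\end{proof}

\subsection{Stretching the neck: compactness, gluing and orientations}

In this subsection we assume (i) or (ii), and put $\omega=0$ in case (i). Take the metric to be a product near $Y$, and take $\omega$ to be pulled back from $Y$ there. Let $X_R$ be obtained from $X$ by inserting a neck $[0,R]\times Y$.

At a reducible configuration on $Y$, the harmonic part of the gradient of the functional is a fixed non-zero form. So the gradient has $L^2$ norm at least some $2\epsilon>0$ at all reducibles. Choose an admissible tame perturbation $\q$ whose $L^2$ norm at reducibles is at most $\epsilon$; any $\q$ of small norm in the Banach space of \cite[\S11.6]{KM} has this bound. Use $\q$ on the neck and on the ends of $W^*$. On collars of $\partial W$ use a generic perturbation that interpolates between $\q$ and zero, as in \cite[\S\S24.1, 24.4]{KM}. Then the moduli spaces on $W^*$, and the family of irreducible moduli spaces on $X_R$ parametrised by $R$, are regular. Let $|a|$ denote the mod 2 grading of a critical point $a$.

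\begin{Pro}\label{pro:neck}
Let $z\in\Alg(W)$ have even degree $d$, and let $h\in H$ satisfy $d(\s+h)=d$. Then
\[
SW_X(\s+h,z)=\varepsilon\sum_a(-1)^{|a|}\sum_{h(\zeta)=h}\bigl\langle z,[M_\zeta(a,W^*,a)]\bigr\rangle ,
\]
where the sum is finite and the sign $\varepsilon$ does not depend on $h$.
\end{Pro}

\begin{proof}
We adapt the proof of the composition law in \cite[\S26.1]{KM}. Write $M(X_R)$ for the moduli space in the $\spinc$ structure $\s+h$.

\emph{Step 1: energy and reducibles.} Multiply all the abstract perturbations by $\tau\in[0,1]$, and consider a solution on $X_R$. Its perturbed topological energies on $W$ and on the neck add up to a constant, which depends only on $c_1(\s+h)$ and $[\omega]$. The energy on $W$ is bounded below independently of $R$ and $\tau$ \cite[\S24.5]{KM}. The energy on the neck is twice the drop of the functional, so it is non-negative. Hence both are bounded independently of $R$ and $\tau$.

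Along a reducible solution the functional would drop by at least $\epsilon^2R$. So there is an $R_0$ such that no reducible solution exists for $R\ge R_0$ and $\tau\in[0,1]$. We may assume that $M(X_{R_0})$ is regular. At $\tau=0$ the equations are the usual ones, perturbed by a 2-form. The cobordism obtained by varying $\tau$, made transverse by a small further perturbation, therefore gives
\[
SW_X(\s+h,z)=\langle z,[M(X_{R_0})]\rangle .
\]

\emph{Step 2: compactness.} Take a sequence of solutions on $X_R$ with $R\to\infty$. By Step 1 we may apply the compactness theorem for compact manifolds with boundary to $W$ with finite collars attached \cite[\S24.5]{KM}, and the compactness theorem for long cylinders to the neck \cite[\S16.2]{KM}. A subsequence converges to a point of
\begin{equation}\label{eq:strata}
M_{\zeta}(a_n,W^*,a_0)\times\breve M_{\zeta_1}(a_0,a_1)\times\dots\times\breve M_{\zeta_n}(a_{n-1},a_n),\qquad n\ge0 .
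\end{equation}
Here the $\breve M$ are spaces of non-constant unparametrised trajectories, and the concatenated homotopy class closes up to $\s+h$. The energy bound leaves only finitely many non-empty spaces \eqref{eq:strata}. The indices of the factors add up to $d$, so \eqref{eq:strata} has dimension $d-n$.

Adding these spaces at $R=\infty$ turns $\bigcup_{R\ge R_0}M(X_R)$ into a compact $(d+1)$-dimensional space $M^+$ stratified by manifolds. Its $d$-dimensional strata are $M(X_{R_0})$ and the spaces $M_\zeta(a,W^*,a)$ with $h(\zeta)=h$. By unique continuation, restriction to $W$ is a continuous map $M^+\to\B^\sigma(W)$.

\emph{Step 3: gluing.} Let $[\gamma]\in M_\zeta(a,W^*,a)$. Attach collars of length $L$ to $W$, obtaining $W_L$, with $L$ so large that $\gamma$ is close to the constant solution $a$ outside $W_L$. The irreducible solutions on $W_L$ form a Hilbert manifold, with a restriction map $\mathrm{res}$ to $\B^*(Y)\times\B^*(Y)$.

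By \cite[Theorem 18.2.1]{KM}, the solutions near $a$ on a cylinder of large length $T$ are parametrised by a fixed ball. Their pairs of boundary values define embeddings $\mu_T$ of this ball in $\B^*(Y)\times\B^*(Y)$. As $T\to\infty$ these converge smoothly to the corresponding embedding $\mu_\infty$ for two half-infinite cylinders.

Irreducible configurations have trivial stabiliser. So a solution on $W_L$ and a solution on the cylinder with the same boundary values patch to exactly one gauge equivalence class on the closed manifold, whether or not the cylinder separates. Thus, near $[\gamma]$, the space $M(X_R)$ is the fibre product of $\mathrm{res}$ and $\mu_{R-2L}$, while $M_\zeta(a,W^*,a)$ is the fibre product of $\mathrm{res}$ and $\mu_\infty$. Regularity says that the latter is transverse. By the implicit function theorem, a neighbourhood of $[\gamma]$ in $M^+$ is the product of a neighbourhood in $M_\zeta(a,W^*,a)$ with an interval $(R_1,\infty]$.

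\emph{Step 4: orientations.} Write $\#$ for the gluing of Fredholm operators along cylindrical ends. If $Q$ is an operator on $W^*$ with equal limits at the two ends, write $Q^\circ$ for the operator on $X$ obtained by gluing the ends. Gluing induces associative isomorphisms of determinant lines, and interchanging two factors of indices $i$ and $i'$ introduces the sign $(-1)^{ii'}$; see \cite[\S20]{KM} and \cite[Chapter 12]{Fr2}.

Fix a reducible configuration on $Y$. Let $L_0$ be its extended Hessian, made invertible by adding a small constant. A reducible configuration on $W^*$ with this limit at both ends gives an operator $Q_0$. It is the sum of a complex-linear Dirac operator and a real operator that does not depend on the configuration. So the homology orientation of $W$ orients $Q_0$. Gluing preserves complex orientations. Hence the induced orientation of $Q_0^\circ$ differs from the one given by the homology orientation of $X$ by a sign that is independent of the homotopy class of the configuration.

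Let $P$ be the operator on $\R\times Y$ defined by a path from $L_0$ to the extended Hessian at $a$, and let $\bar P$ be defined by the reversed path. The operator $P\#\bar P$ deforms to an invertible translation-invariant one. Orient $P$ and $\bar P$ so that $P\#\bar P$ receives its canonical orientation. By definition \cite[\S25.2]{KM}, $M_\zeta(a,W^*,a)$ is oriented by deforming its linearisation to $\bar P\#Q_0\#P$, with $Q_0$ in the appropriate homotopy class. In particular $Q_0$ has index $d$. Now
\[
(\bar P\#Q_0\#P)^\circ=(Q_0\#P\#\bar P)^\circ ,
\]
and the right side deforms to $Q_0^\circ$. If $P$ has index $i$, moving $\bar P$ from the first position to the last costs $(-1)^{i(d+i)}$, which is $(-1)^i$ because $d$ is even. Also $i\equiv|a|\pmod 2$ up to an additive constant. So the local identification of $M_\zeta(a,W^*,a)$ with $M(X_R)$ in Step 3 changes orientation by $\varepsilon(-1)^{|a|}$, with $\varepsilon$ independent of $a$ and $\zeta$.

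Finally, pull back a transverse \v Cech cocycle representing $z$ to $M^+$. By Stokes' theorem for stratified spaces \cite[\S21]{KM}, its total evaluation on the $d$-dimensional strata, with their boundary orientations, is zero. This is the required identity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:glue} in cases (i) and (ii)]
The space $M_\zeta(a,W^*,a)$ has dimension $d(\s+h(\zeta))$. So those $h$ with $d(\s+h)\ne\deg z$ contribute neither to the left side of \eqref{eq:glue} nor to the diagonal entries of \eqref{eq:entries}. Multiply Proposition \ref{pro:neck} by $\lambda(h)$ and sum over the remaining $h$. By \eqref{eq:weight}, the right side becomes $\varepsilon$ times the alternating trace of the chain map \eqref{eq:entries}. The complex is finite-dimensional over $\Bbbk$, so this equals the alternating trace on homology.
\end{proof}

\subsection{The remaining torsion case}

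In case (iii) there are reducible critical points on $Y$. We avoid them by moving the cut to a hypersurface of type (i) and using the cyclic invariance of the trace.

\begin{proof}[Proof of Theorem \ref{thm:glue} in case (iii)]
Since $c_1(\ft)$ is torsion and the cup product vanishes on $H$, we have $d(\s+h)=d(\s)$ for all $h\in H$. By Proposition \ref{pro:floer}(c), the map $F=\HM(z|W,\s;\lambda)$ has degree $d(\s)-\deg z$. If this is non-zero, both sides of \eqref{eq:glue} vanish. So assume that $\deg z=d(\s)$.

Choose a connected surface of square $m>0$ in the interior of $W$, and blow up $m$ of its points. The proper transform $\Sigma$ has square zero. Extend $\s$ so that $c_1$ is $\pm1$ on each exceptional sphere. Changing one of these signs changes
\[
\kappa=\langle c_1(\s),[\Sigma]\rangle
\]
by $2$, so we can arrange that $\kappa\neq0$. By Propositions \ref{pro:closed}(b) and \ref{pro:floer}(d), blowing up changes neither side of \eqref{eq:glue}, apart from an overall sign. We may therefore assume that $\Sigma$ lies in $W$.

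Let $W_1\subset W$ be the union of a collar of the incoming boundary, a tubular neighbourhood $\Sigma\times D^2$, and a 1-handle joining them. It is a cobordism from $Y$ to $Y'=Y\#(\Sigma\times S^1)$. Its complement $W_2$ is a connected cobordism from $Y'$ to $Y$. The hypersurface $Y'$ is connected and non-separating, and it is of type (i) because $\kappa\ne0$. Cutting $X$ along $Y'$ gives $W'=W_2\cup_YW_1$. Loops in $W$ can be pushed off $W_1$, so we may regard $z$ as an element of $\Alg(W_2)$.

Let $S$ be the Poincar\'e dual of $\Sigma$. The tori $c\times S^1\subset\Sigma\times S^1$ bound in $\Sigma\times D^2$, so the group attached to $Y'$ is $H'=H+\Z S$. This sum is direct, because $c_1(\s)$ pairs trivially with $H$ and non-trivially with $S$. Extend $\lambda$ to $H'$ by $\lambda(S)=1$. Since
\[
d(\s+h+nS)=d(\s)+n\kappa ,
\]
only the terms with $n=0$ survive in the formula for $Y'$, which we have already proved. Thus
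\begin{equation}\label{eq:moved}
\sum_{h\in H}\lambda(h)\,SW_X(\s+h,z)=\pm\Lef\bigl(\HM(z|W',\s;\lambda)\bigr).
\end{equation}

The construction of $\Gamma_W$ applies equally to $W_1$ and $W_2$. For the restrictions of $\s$, the two composite morphisms are $\Gamma_W$ and $\Gamma_{W'}$. Let $F_1=\HM(1|W_1,\s)$ and $F_2=\HM(z|W_2,\s)$. They commute with $j$, so they restrict to maps between the finite-dimensional reduced groups of $Y$ and $Y'$.

Every class in $H_2(Y)$ is homologous in $W_1$ to a class in $Y'$. So the restrictions of $\s$ to $W_2$ and $W_1$ glue uniquely over $W'$, and Proposition \ref{pro:floer}(a) gives $F_1F_2=\pm\HM(z|W',\s;\lambda)$. In the other order they glue to the structures $\s|_W+nS$, $n\in\Z$. Hence $F_2F_1=\pm F+\sum_{n\ne0}F^{(n)}$, where $F^{(n)}$ has degree $n\kappa\neq0$ and so has trace zero. Therefore
\[
\Lef\bigl(\HM(z|W',\s;\lambda)\bigr)=\pm\Lef(F_1F_2)=\pm\Lef(F_2F_1)=\pm\Lef(F),
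\]
where the middle sign depends only on the parity of $F_1$. Together with \eqref{eq:moved} this proves \eqref{eq:glue}.
\end{proof}

\section{Vanishing theorems for 4-dimensional invariants}

Assume for the next two subsections that $b_1=b_1(X)>0$. A primitive class $y\in H^1(X;\Z)$ is dual to a connected non-separating hypersurface $Y$ \cite{MP}. By the Mayer--Vietoris sequence, the image of $H_1(W;\Z)$ in $H_1(X;\Z)$ is $\ker y$. The infinite cyclic cover $X_\infty$ is a union of copies of $W$, and we write $W^n$ for a union of $n$ consecutive copies.

Let $\rho_y$ be the rank of $H_1(X_\infty;\Q)$ over $\Q[t^{\pm1}]$. The quotient of this module by $t-1$ is $\ker y\otimes\Q$, so $\rho_y\le b_1-1$. The ranks of the boundary matrices of a finite cell structure can only drop under the specialisation $\Z[H_1(X)/\Tors]\to\Z[t^{\pm1}]$ given by $y$. They do not drop if $y$ takes distinct values on the monomials of suitable non-zero minors. Hence $\rho(X)\le\rho_y$, with equality for $y$ outside finitely many hyperplanes. We call such $y$ \emph{generic}.

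\subsection{Nilpotent cobordism maps}

\begin{Pro}\label{pro:nilmap}
Let $z=U^k\gamma_1\cdots\gamma_l\in\Alg(W)$. Suppose that $k\ge1$, or that for some $n$ the $nl$ copies of the $\gamma_i$ are linearly dependent in $H_1(W^n;\Q)$. Then $SW_X(\s,z)=0$ for every $\s$.
\end{Pro}
\begin{proof}
If $l$ is odd, take the connected sum with $S^1\times S^3$ inside $W$ and multiply $z$ by the new loop. The hypothesis persists, and by Proposition \ref{pro:closed}(c) the invariant changes at most by a sign. So we may assume that $z$ has even degree. Put $F=\HM(z|W,\s;\lambda)$.

If $k\ge1$, Proposition \ref{pro:floer}(b) gives $F=UF_0$, where $F_0$ commutes with $U$. So $F$ is nilpotent by Lemma \ref{lem:nil}. Under the second hypothesis, Proposition \ref{pro:floer}(a) writes $F^n$ as a sum of maps induced by $W^n$, in each of which the product of the $n$ copies of $z$ is inserted. That product is zero in $\Alg(W^n)$, so $F^n=0$.

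In both cases $F$ is nilpotent and homogeneous for the mod 2 grading, so $\Lef(F)=0$. This holds for every admissible $\lambda$. By Theorem \ref{thm:glue}, $SW_X(\s,z)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vanish} for $l<b_1$]
Define $\Omega\in\Lambda^lH^1(X;\Q)$ by
\[
\Omega(\gamma_1,\dots,\gamma_l)=SW_X(\s,U^k\gamma_1\cdots\gamma_l).
\]
By hypothesis $\Omega\ne0$. Since $l<b_1$, the classes $y$ with $y\wedge\Omega=0$ form a proper subspace. Choose a generic primitive $y$ outside it. Then $\Omega$ restricts non-trivially to $\ker y$, so there are loops $\gamma_1,\dots,\gamma_l$ in $W$ on which $\Omega$ is non-zero.

By Proposition \ref{pro:nilmap}, $k=0$ and the copies of the $\gamma_i$ are independent in every $H_1(W^n;\Q)$. Any linear relation in $H_1(X_\infty;\Q)$ already holds in some $W^n$. So lifts of the $\gamma_i$ generate a free $\Q[t^{\pm1}]$-submodule of rank $l$, and $l\le\rho_y=\rho(X)$.
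\end{proof}

\subsection{Cyclic covers and the top exterior power}

Let $p$ be an odd prime and $G=\Z/p$. In this subsection equivariant cohomology has coefficients in $\mathbb F_p$, and $v\in H^2(BG)$ is the Chern class of the standard character. We first state the localisation formula in the form that we need.

Let $s$ be an equivariant Fredholm section of a Hilbert bundle over a Hilbert $G$-manifold $\cZ$. Assume that it has index $D$, compact zero set and oriented determinant line. Assume also that the induced section of the invariant subbundle over $\cZ^G$ is transverse to zero, with zero set $M$. Along $M$ the linearisation splits into an invariant part and a moving part. Fix complex structures on the non-trivial irreducible real representations of $G$. Then the moving part is complex linear, and its index is a virtual complex $G$-bundle $\nu$ on $M$. The given orientation and the complex orientation of $\nu$ together orient $M$.

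\begin{Lem}\label{lem:loc}
For $\alpha\in H^n_G(\cZ)$ put
\[
I(\alpha)=\int_M\alpha\cdot e(\nu)^{-1}\in H^*(BG)[v^{-1}].
\]
If $n<D$ then $I(\alpha)=0$. If $n=D$ then $I(\alpha)$ is the evaluation, modulo $p$, of $\alpha$ on the zero set of a generic small non-equivariant perturbation of $s$.
\end{Lem}
\begin{proof}
By compactness, finitely many sections span the cokernel of the linearisation at every zero of $s$. Adding their translates gives a finite-dimensional representation $E$ and an equivariant bundle map $\phi$ from $E$ that is onto all the cokernels. Near $s^{-1}(0)\times\{0\}$, the set $N=\{(x,e):s(x)=\phi_x(e)\}$ is an oriented $G$-manifold of dimension $D+\dim E$. The projection $\psi:N\to E$ has zero set $s^{-1}(0)$.

Let $\tau$ be the equivariant Thom class of $E$. Then $\psi^*\tau$ defines a compactly supported class, and $\int_N\alpha\,\psi^*\tau$ lies in $H^{n-D}(BG)$. This integral is zero for $n<D$, and it is the stated evaluation for $n=D$.

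By the localisation theorem \cite[Chapter III]{tD}, after inverting $v$ it equals the integral over $N^G$ of $\alpha\,\psi^*\tau$ divided by the Euler class of the normal bundle. On $N^G$, the class $\psi^*\tau$ is the Euler class of the moving part of $E$ times the Poincar\'e dual of $M$. Along $M$, the normal bundle minus the moving part of $E$ is $\nu$. So the integral equals $I(\alpha)$.
\end{proof}

On each component of $M$, the class $e(\nu)^{-1}$ is $c\,v^{-\mathrm{rk}\,\nu}$ plus terms of positive degree on $M$. The constant $c\in\mathbb F_p^\times$ depends only on the fibre of $\nu$ as a virtual representation.

Fix a generic primitive $y$, and let $\pi:X_p\to X$ be the associated $p$-fold cyclic cover. It has $b^+(X_p)\ge2$ and $d(\pi^*\s)=p\,d(\s)$. The first Betti number of $X$ twisted by the character $\xi^y$ is $\rho_y$ for all but finitely many $\xi\in\C^*$. So for large $p$
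\begin{equation}\label{eq:betti}
b_1(X_p)=b_1+(p-1)\rho(X).
\end{equation}
By Lemma \ref{lem:bplus}, either $W$ contains a surface of positive square, or $Y$ contains a surface that is non-torsion in $X$. We may take this surface to be connected and of genus $g\ge1$. It lifts to a non-torsion surface of non-negative square in every $X_p$. Proposition \ref{pro:closed}(d) gives
\begin{equation}\label{eq:uniform}
SW_{X_p}(\pi^*\s,U^gz)=0\qquad\text{for all $p$ and all $z$.}
\end{equation}

Choose a metric and a 2-form perturbation on $X$ for which the moduli space $M(X,\s)$ is regular and has no reducibles, and pull them back to $X_p$. Reducibles exist exactly when a certain self-dual harmonic form vanishes, and the form on $X_p$ is the pull-back of the form on $X$. So there are none on $X_p$. The equations thus define an equivariant Fredholm section, with compact zero set, over the space $\B^*(X_p,\pi^*\s)$ of irreducible configurations modulo gauge.

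\begin{proof}[Proof of Theorem \ref{thm:vanish} for $l=b_1$]
Let $\gamma_1,\dots,\gamma_{b_1}$ be a basis of $H_1(X;\Z)/\Tors$, and suppose that
\[
m=SW_X(\s,U^k\gamma_1\cdots\gamma_{b_1})\ne0,\qquad \rho(X)\le b_1-2 .
\]
We shall derive a contradiction. Take $p>\max(|m|,g)$, large enough for \eqref{eq:betti}.

Fix a $\spinc$ connection $A$ on $X$. The harmonic part of the difference from $A$ defines a map from $\B^*(X,\s)$ to the Picard torus $\mathbb T=H^1(X;\R)/H^1(X;\Z)$. By Sard's theorem we can choose $A$ so that the $p$ points $jy/p$, $j\in\Z/p$, are regular values on $M(X,\s)$. Their fibres $M_j$ are closed oriented manifolds of dimension $2k$, and $\langle U^k,[M_j]\rangle=\pm m$ with a sign independent of $j$.

Let $\cZ\subset\B^*(X_p,\pi^*\s)$ be the fibre through $\pi^*A$ of the analogous map for $X_p$. In Coulomb gauge,
\[
\cZ=\{(\pi^*A+a,\Phi): a\in\mathrm{im}\,d^*,\ \Phi\ne0\}/S^1 .
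\]
By \eqref{eq:betti}, the equations restricted to $\cZ$ have index
\[
D=p(2k+b_1)-b_1(X_p)=2pk+(p-1)\bigl(b_1-\rho(X)\bigr)\ \ge\ 2(pk+p-1).
\]
The group $G$ acts on the set of pairs $(\pi^*A+a,\Phi)$, commuting with $S^1$. So the circle bundle over $\cZ$ is equivariant. Its Chern class $u\in H^2_G(\cZ)$ lifts $U$, for the appropriate sign convention.

A point of $\cZ$ is fixed exactly when $a$ is invariant and $\Phi$ is an eigenvector of the generator of $G$. So $\cZ^G$ has $p$ pieces $\cZ_j$, one for each eigenvalue. The harmonic map $X\to S^1$ that represents $y$ has a $p$th root $f:X_p\to S^1$, which the generator multiplies by $e^{2\pi i/p}$. A suitable power of the gauge transformation $f$ makes the configurations in $\cZ_j$ invariant. With a suitable labelling, this identifies $\cZ_j$ with the fibre of $\B^*(X,\s)\to\mathbb T$ over $jy/p$. The zero set in $\cZ_j$ is therefore $M_j$, cut out transversely, and $u|_{\cZ_j}=U\pm jv$.

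The fibre of $\nu$ at a point of $M_j$ is the moving index of the full deformation operator on $X_p$, minus the moving part of $H^1(X_p;\R)$. All the $M_j$ lie in the connected space $\B^*(X,\s)$, which pull-back maps continuously into the fixed set of $\B^*(X_p,\pi^*\s)$. The moving index is defined over this whole space, and so is the comparison between the orientations on $X$ and on $X_p$. Hence the constant $c$ is the same for all $j$, and the two orientations of $M_j$ differ by a sign independent of $j$.

Now take
\[
\alpha=u^{p-1}\,(u^p-v^{p-1}u)^k,\qquad \deg\alpha=2(pk+p-1)\le D .
\]
On $M_j$ we have $u^p-v^{p-1}u=U^p-v^{p-1}U$ and $U^{k+1}=0$. Therefore
\[
\alpha|_{M_j}=(-1)^k\,j^{p-1}\,v^{(k+1)(p-1)}\,U^k .
\]
This has top degree on $M_j$, so only the leading term of $e(\nu)^{-1}$ contributes to $I(\alpha)$. Since $\sum_jj^{p-1}=-1$ in $\mathbb F_p$, we find that $I(\alpha)$ is $\pm c\,m$ times a power of $v$. In particular $I(\alpha)\ne0$.

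If $\rho(X)<b_1-2$, then $\deg\alpha<D$ and Lemma \ref{lem:loc} gives $I(\alpha)=0$. If $\rho(X)=b_1-2$, the lemma gives
\[
I(\alpha)\equiv\pm SW_{X_p}(\pi^*\s,\,U^{pk+p-1}\,\Theta)\pmod p,
\]
where $\Theta$ generates the top exterior power of $H_1(X_p;\Z)/\Tors$. This vanishes by \eqref{eq:uniform}, because $p-1\ge g$. Either way we have a contradiction.
\end{proof}

\begin{Rem}\label{rem:second}
Lemma \ref{lem:loc} also proves Corollary \ref{cor:simple}(a) directly. Let $d(\s)=2k>0$, let $p$ be prime to the order of $\Tors\,H^2(X;\Z)$, and take $\cZ=\B^*(X_p,\pi^*\s)$.

A configuration whose class is fixed by $G$ is preserved by a unique lift of the action. So it descends to a $\spinc$ structure $\s'$ on $X$ with $\pi^*\s'\cong\pi^*\s$. The transfer gives $p(\s'-\s)=0$, whence $\s'=\s$. A gauge transformation between two irreducible configurations is unique, so one between two pull-backs is invariant. Thus $\cZ^G=\B^*(X,\s)$.

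Let $\alpha$ be the $k$th power of the equivariant Euler class of the sum of the base-point line bundles at the $p$ lifts of a point of $X$. It lifts $U^{pk}$, and it restricts to $(U^p-v^{p-1}U)^k$ on $\cZ^G$. The lemma gives
\[
SW_{X_p}(\pi^*\s,U^{pk})\equiv\pm c\;SW_X(\s,U^k)\pmod p .
\]
By \eqref{eq:uniform} the left side is zero for $p\ge g$. So $SW_X(\s,U^k)$ is divisible by all large primes, and it vanishes.
\end{Rem}

\subsection{Manifolds with $b_1=0$}\label{sub:zero}

Theorem \ref{thm:vanish} leaves one place where a factor of $U$ could occur. That place is equivalent to the open case of the conjecture.

\begin{Pro}
The following statements are equivalent.
\begin{enumerate}
\item[(a)] Every $X$ with $b_1(X)=0$ has simple type.
\item[(b)] Alternative (b) of Theorem \ref{thm:vanish} occurs only with $k=0$.
\item[(c)] $SW_X(\s,Uz)=0$ for all $X$, $\s$ and $z\in\Alg(X)$.
\end{enumerate}
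\end{Pro}
\begin{proof}
We use Proposition \ref{pro:closed}(c). Surgery on a basis of $H_1(X;\Z)/\Tors$ turns $SW_X(\s,U^k\gamma_1\cdots\gamma_{b_1})$ into the value on $U^k$ of an invariant of a manifold with $b_1=0$ and the same $b^+$. So (a) implies (b). Connected sum with $S^1\times S^3$ shows that (b) implies (a). Statements (a) and (b), together with Theorem \ref{thm:vanish}, give (c), and (c) contains (a).
\end{proof}

We end with an application to surgery on null-homologous tori, a standard way of changing a smooth structure. It can alter the invariants with $d(\s)=0$, but not the others.

\begin{Cor}
Let $b_1(X)=0$ and let $T\subset X$ be a null-homologous embedded torus. Let $X'$ be obtained by removing $T\times D^2$ and regluing it so that the core torus is again null-homologous. Every $\s$ agrees on the complement with a unique $\s'$ on $X'$, and
\[
SW_{X'}(\s',U^k)=\pm SW_X(\s,U^k)\qquad\text{for all }k\ge1 .
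\]
In particular, $X'$ has simple type if and only if $X$ does.
\end{Cor}
\begin{proof}
Let $N$ be the complement of $T\times D^2$. For a primitive $c\in H_1(\partial N;\Z)$, let $N_c$ be the filling with meridian $c$. Since $[T]=0$, the group $H^1(N;\Z)$ is generated by a class $y$ that takes the value $1$ on the meridian $\mu$ of $T$, and $b^+(N)=b^+(X)$. The core of $N_c$ is null-homologous exactly when $y(c)=\pm1$. The structure $\s$ is torsion on $\partial N$, so $\s|_N$ extends over every filling. The extension is unique when the core is null-homologous.

Let $f(c)$ be the sum of the invariants of $N_c$ on $U^k$, taken over the extensions of $\s|_N$. The product formula of Morgan, Mrowka and Szab\'o \cite{MMS} says that, with compatible homology orientations, $f$ is the restriction of a linear function on $H_1(\partial N;\Z)$. (Its zero-dimensional case is enough here, by Proposition \ref{pro:closed}(b).)

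Complete $\mu$ to a basis $\mu,\alpha,\beta$ with $y(\alpha)=y(\beta)=0$. The fillings $N_\alpha$ and $N_\beta$ have $b_1=1$ and $b^+\ge2$. By Corollary \ref{cor:simple}(a), $f(\alpha)=f(\beta)=0$. Hence $f(c)=y(c)f(\mu)$ for every primitive $c$. For the meridian of $X'$ we have $y(c)=\pm1$, which gives the result.
\end{proof}

\end{document}
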